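\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{url,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Var}{{\rm Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Stochastic filters and a space of Nagata dimension one\\ that does not embed into $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
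A metric space has Nagata dimension at most one when, at every scale, two colors suffice to split it into small and well separated pieces. Trees, series-parallel graphs and Laakso spaces have this property, and they all admit bi-Lipschitz embeddings into $L_1$. Cheeger and Kleiner proved that such an embedding exists for every compact space that is one-dimensional in an a priori stronger sense, called Lipschitz dimension one. David asked whether the two notions actually differ.

In this article, we construct a compact metric space of Nagata dimension one that has no bi-Lipschitz embedding into $L_1$. This answers David's question, and shows that the theorem of Cheeger and Kleiner does not extend to the Nagata dimension. The space lies above a square. Its dimension is bounded with Mappers computed from stochastic filters, which are uniformly close to the projection onto the square but take their values in a graph. We also obtain finite metric graphs that are uniformly one-dimensional and whose $L_1$ distortion is unbounded.
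\end{abstract}

\section{Introduction}\label{sec:intro}

Deciding which metric spaces embed into $L_1$ with bounded distortion is a central problem of metric geometry, in part because of its connection with cuts and multicommodity flows~\cite{GNRS}. Many positive results concern spaces of small \emph{Nagata dimension}, the scale-invariant version of the covering dimension~\cite{LS}. Trees and series-parallel graphs embed into $L_1$~\cite{GNRS}, and so do planar graphs, according to the recent preprint~\cite{OAI}. Graphs of bounded treewidth have Nagata dimension at most one, and planar graphs at most two~\cite{Liu}. Finite dimension is not sufficient in general: the Heisenberg group has Nagata dimension three~\cite{LR} and does not embed~\cite{CK10}. Other non-embeddable doubling spaces, and sharp quantitative bounds, can be found in~\cite{LeeSid,NY}.

In dimension one, there were good reasons to expect a positive answer. Lang and Schlichenmaier~\cite{LS} proved that a space of Nagata dimension one embeds into a product of two trees once its metric is raised to a small power. Cheeger and Kleiner~\cite{CK13} proved that a compact space embeds into $L_1$, with no change of metric, as soon as it has \emph{Lipschitz dimension} at most one. This means that a single real-valued Lipschitz function cuts it into small pieces at all scales. David~\cite{David} showed that the Lipschitz dimension is at least the Nagata dimension, and that they vanish together. He asked whether a compact space of Nagata dimension one can have Lipschitz dimension larger than one. If not, all compact spaces of Nagata dimension one would embed into $L_1$. Lipschitz dimension one has since been established for particular classes, such as quasiconformal trees~\cite{FG}. To our knowledge, both David's question and the embedding question have remained open.

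Our approach can be described in the language of Topological Data Analysis. The \emph{Mapper}~\cite{SMC} describes a space by pulling back a cover through a function, called the \emph{filter}, and by splitting the preimages into clusters. Carri\`ere and Michel~\cite{CM} analyze it when the true filter is replaced by a surrogate, which is random and takes its values in a graph drawn in the codomain. In their bound, the surrogate enters only through the resolution of the cover and through its uniform distance to the true filter. Our construction has a similar surrogate at every scale. Our true filter is the projection onto a square. No continuous map from a square to a fine grid is close to the identity, but such a surrogate does exist if it may depend on hidden random angles. The Mappers of these surrogates show that the total space is one-dimensional. Yet lines in all directions still lift to this space, and this is enough to prevent an embedding. We use the terminology of~\cite{CM}, but none of its theorems.\\

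\textbf{Contributions.} We prove two main results.
\begin{itemize}
\item There is a compact metric space of Nagata dimension one that admits no bi-Lipschitz embedding into any $L_1$ space (Theorem~\ref{th:main}). One is the smallest possible value, since spaces of Nagata dimension zero are bi-Lipschitz equivalent to ultrametric spaces.
\item This space has Lipschitz dimension larger than one, which answers David's question (Corollary~\ref{cor:david}). Moreover, the failure of embeddability already occurs for finite metric graphs with a common bound on the constant in the definition of the dimension (Corollary~\ref{cor:graphs}).
\end{itemize}

Section~\ref{sec:background} recalls the two notions of dimension and explains how Mappers bound the first one. The space is built in Section~\ref{sec:construction}, where the main results are stated. Section~\ref{sec:applications} contains the applications, and Section~\ref{sec:conc} lists some remaining questions. The longer proofs are in Appendix~\ref{app:proofs}.

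\section{Background on dimensions and Mappers}\label{sec:background}

We first define the Nagata and Lipschitz dimensions (Section~\ref{subsec:dims}), and then give the criterion that we use to bound the Nagata dimension (Section~\ref{subsec:mapper}). Throughout, $C$ denotes a positive absolute constant whose value may vary between occurrences.

\subsection{Nagata and Lipschitz dimensions}\label{subsec:dims}

Let $(\X,d)$ be a metric space and $r>0$. An \emph{$r$-chain} is a finite sequence of points in which consecutive points are at distance at most $r$. The \emph{$r$-components} of a subset $Y$ are the classes of points that can be joined by $r$-chains in $Y$. They are the clusters of single linkage with parameter $r$.

\begin{definition}
The space $\X$ has \emph{Nagata dimension at most $n$ with constant $c$} if, for every $r>0$, its points can be colored with $n+1$ colors in such a way that the $r$-components of each color class have diameter at most $cr$.
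\end{definition}

Up to the value of $c$, this is equivalent to the usual definition by covers~\cite[Proposition~2.5]{LS}.

\begin{definition}[\cite{CK13}]
A Lipschitz map $f:\X\to\R^n$ is \emph{Lipschitz light} if there is $c$ such that, for every $r>0$ and every $W\subseteq\R^n$ of diameter at most $r$, the $r$-components of $f^{-1}(W)$ have diameter at most $cr$. The \emph{Lipschitz dimension} of $\X$ is the least $n$ for which such a map exists, and is infinite if there is none.
\end{definition}

\begin{theorem}[\cite{CK13}]\label{th:CK}
A compact metric space of Lipschitz dimension at most one admits a bi-Lipschitz embedding into $L_1$.
\end{theorem}

\subsection{Mappers with values in a grid}\label{subsec:mapper}

\textbf{Cover.} For $k\in\N=\{0,1,\dots\}$, let $\rho_k=5^{-k}$. We divide $[0,1]^2$ into $25^k$ closed squares of side $\rho_k$, called the \emph{cells of level $k$}, and we let $\Gamma_k$ be the union of their boundaries. We partition the grid $\Gamma_k$ into \emph{pieces} of two types. A \emph{cross} consists of the points of $\Gamma_k$ at distance at most $\rho_k/4$ from a given vertex. A \emph{segment} is what remains of an edge when the crosses are removed. Let $\Scal_k$ be the set of pieces. Two distinct pieces of the same type are at distance at least $\rho_k/4$.\\

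\textbf{Clusters.} Given a filter $q:\X\to\Gamma_k$ and $r>0$, the nodes of its Mapper are the $r$-components of the sets $q^{-1}(S)$, $S\in\Scal_k$. If these nodes are small at every level, then $\X$ is one-dimensional.

\begin{lemma}\label{lem:criterion}
Let $\X$ be bounded and $0<\varepsilon<1/12$. Assume that, for every $k$, there is a $3$-Lipschitz map $q_k:\X\to\Gamma_k$ such that the $\varepsilon\rho_k$-components of the sets $q_k^{-1}(S)$, $S\in\Scal_k$, have diameter at most $C\rho_k$. Then the completion of $\X$ has Nagata dimension at most one.
\end{lemma}

\begin{proof}
If $r>\varepsilon$, one color is enough because $\X$ is bounded. Otherwise, choose $k$ with $\varepsilon\rho_{k+1}<r\le\varepsilon\rho_k$, and color $x$ with the type of the piece containing $q_k(x)$. As $3r<\rho_k/4$, a monochromatic $r$-chain stays in the preimage of one piece. Its diameter is thus at most $C\rho_k\le 5Cr/\varepsilon$. To color the completion at scale $r$, give each point the color, at scale $3r$, of a point of $\X$ within distance $r$ of it.
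\end{proof}

\section{A one-dimensional space above a square}\label{sec:construction}

We now construct our space. We define the filters first (Section~\ref{subsec:filters}), then the metric (Section~\ref{subsec:metric}), and we state the results in Section~\ref{subsec:results}. We write $\T=\R/2\pi\Z$, and $\|\theta\|_\T$ for the distance from $\theta$ to $0$ in $\T$.

\subsection{Stochastic filters}\label{subsec:filters}

\paragraph{Cells and families.} Let $Q$ be a cell of level $k$, with center $c_Q$. For $p\in\R^2$, let $|p|_Q=\|p-c_Q\|_\infty/\rho_k$, so that $Q=\{|p|_Q\le1/2\}$. The \emph{core} of $Q$ is $\{|p|_Q\le1/4\}$. Let $\lambda_Q(p)$ be equal to $1$ if $|p|_Q\le3/10$, to $0$ if $|p|_Q\ge2/5$, and affine in $|p|_Q$ in between. This function is $10/\rho_k$-Lipschitz.

Among the $25$ cells of level $k+1$ contained in $Q$, the $9$ that do not touch $\partial Q$ are the \emph{inner children} of $Q$. A cell that is not an inner child of any cell is a \emph{root}, and $\Rcal$ denotes the countable set of roots. For a root $R$ of level $\ell$ and for $k\ge\ell$, let $\C_k(R)$ be the set of cells obtained from $R$ by passing $k-\ell$ times to an inner child. Its cardinality is $N_{R,k}=9^{k-\ell}$. Every cell of level $k$ belongs to $\C_k(R)$ for exactly one root $R$.

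\paragraph{Angles.} Passing repeatedly to inner children defines a self-similar Cantor set in each cell $Q$. It lies in the core of $Q$, because $\sum_{j\ge1}5^{-j}=1/4$. Let $\nu_Q$ be its natural probability measure, which is the average of the measures $\nu_P$ over the inner children $P$ of $Q$. With $(x,y)^\perp=(-y,x)$, we set
$$A_Q(p)=\int\frac{(p-a)^\perp}{|p-a|^2}\,d\nu_Q(a).$$
For $p$ outside the core of $Q$, we also define the average angle
$$\varphi_Q(p)=\arg(p-c_Q)+\int{\rm Arg}\,\frac{p-a}{p-c_Q}\,d\nu_Q(a)\in\T,$$
where $\R^2$ is identified with $\mathbb C$ and ${\rm Arg}$ is the principal argument.

\begin{lemma}\label{lem:angles}
Let $Q$ be a cell of level $k$. The field $A_Q$ is continuous on $\R^2$, and $|A_Q|\le C/\rho_k$. Outside the core of $Q$, the function $\varphi_Q$ is smooth and $\nabla\varphi_Q=A_Q$. Moreover, $\varphi_Q$ is a bijection from $\partial Q$ onto $\T$, and for $q,q'\in\partial Q$,
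$$C^{-1}|q-q'|\le\rho_k\|\varphi_Q(q)-\varphi_Q(q')\|_\T\le C|q-q'|.$$
\end{lemma}

The proof is in Appendix~\ref{app:prelim}. By self-similarity, we also have
\begin{equation}\label{eq:selfsim}
N_{R,k}\,A_R=\sum_{P\in\C_k(R)}A_P.
\end{equation}

\paragraph{Hidden variables.} We attach an angle to each root and a sign to each level. That is, we let
$$\K=\R^2\times\T^{\Rcal}\times\{-1,1\}^{\N},$$
with the product topology, and we write its points as $x=(p,z,s)$. Let $\mu$ be the product of the Lebesgue measure and of the uniform probability measures, and let $\K_0=\{x\in\K: p\in[0,1]^2\}$. A polygonal path in the plane is \emph{lifted} to $\K$ by keeping $s$ fixed and solving $dz_R=A_R(p)\cdot dp$ for every root $R$. In particular, each $v\in\R^2$ defines a continuous flow
$$\Phi_v^t(p,z,s)=\Big(p+tv,\ \Big(z_R+\int_0^tA_R(p+\tau v)\cdot v\,d\tau\Big)_{R\in\Rcal},\ s\Big).$$
These flows preserve $\mu$, since they act by translations on the plane and on each fiber. They are modeled on the horizontal lines of the Heisenberg group, with $\nu_R$ in place of the area measure.

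Let $U_{R,k}\subseteq\R^2$ be the complement of the cores of the cells of $\C_k(R)$. When $p\in U_{R,k}$, we define $\sigma_{R,k}(x)\in[0,2\pi)$ by
\begin{equation}\label{eq:sigma}
\sigma_{R,k}(x)\equiv N_{R,k}\,z_R-\sum_{P\in\C_k(R)}\varphi_P(p)\pmod{2\pi}.
\end{equation}
By~\eqref{eq:selfsim}, this number is constant along the lift of any path in $U_{R,k}$. In what follows, the product of $\sigma_{R,k}$ with a vanishing factor is zero, even where $\sigma_{R,k}$ is undefined.

\paragraph{Filters.} Let $x\in\K_0$, let $Q$ be a cell of level $k$ containing $p$, and let $R$ be the root with $Q\in\C_k(R)$. We define $q_k(x)$ as the unique point of $\partial Q$ such that
\begin{equation}\label{eq:filter}
\varphi_Q(q_k(x))=N_{R,k}\,z_R-\sum_{P\in\C_k(R)\setminus\{Q\}}\varphi_P(p)-(1-\lambda_Q(p))\,\sigma_{R,k}(x).
\end{equation}
When $p$ is outside the core of $Q$, this reads
\begin{equation}\label{eq:filter2}
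\varphi_Q(q_k(x))=\varphi_Q(p)+\lambda_Q(p)\,\sigma_{R,k}(x).
\end{equation}
Hence $q_k(x)=p$ when $p\in\partial Q$, and the filter $q_k:\K_0\to\Gamma_k$ is well defined. It satisfies $|q_k(x)-p|\le\sqrt2\rho_k$. For fixed $p$, it is a random point of $\partial Q$, whose angle is uniform when $p$ is near the center of $Q$, and which concentrates at $p$ as $p$ approaches $\partial Q$.

\subsection{The metric}\label{subsec:metric}

Besides $p$, we use three kinds of \emph{coordinates of level $k$} on $\K_0$.
\begin{itemize}
\item {\bf Displacements.} For each cell $Q$ of level $k$, let $\Delta_Q(x)=q_k(x)-p$ if $p\in Q$, and $\Delta_Q(x)=0$ otherwise.
\item {\bf Slits.} For each root $R$ of level at most $k$, let $g_{R,k}(x)=\beta_{R,k}(p)\,\sigma_{R,k}(x)$, where
$$\beta_{R,k}(p)=\min\big\{\rho_k,\ \dist\big(p,\R^2\setminus(R\cap U_{R,k})\big)\big\}.$$
\item {\bf Sheets.} Let $h_k(x)=s_k\,b_k(p)$, where $b_k=\rho_k\sum_Q\lambda_Q$ and the sum is over the cells of level $k$. The function $b_k$ is $10$-Lipschitz.
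\end{itemize}
We say that $g_{R,k}$ and the $\Delta_Q$, $Q\in\C_k(R)$, are \emph{attached} to $R$. They depend only on $p$ and $z_R$, and they vanish unless $p$ is in the interior of $R$.

The displacements make the filters Lipschitz. The slits jump when $\sigma_{R,k}$ passes through $0$, which prevents chains from drifting in the hidden angles. The sheets double the middle of each cell, as in the diamond and Laakso constructions~\cite{GNRS,Laakso,CK13}, but with squares instead of intervals.

\begin{definition}
For $x,y\in\K_0$, let $d(x,y)=\sup_f|f(x)-f(y)|$, where $f$ ranges over $p$ and the coordinates of all levels. The space $\X$ is the completion of the metric space obtained from $(\K_0,d)$ by identifying points at distance zero.
\end{definition}

We regard functions on $\X$ as functions on $\K_0$. Let $\tau_k:\K\to\K$ be the map that changes the sign $s_k$. It preserves $\mu$ and commutes with the flows.

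\begin{proposition}\label{prop:basic}
The following properties hold.
\begin{enumerate}
\item The space $\X$ is compact, and the natural map $\K_0\to\X$ is Borel.
\item Each filter $q_k$ is $3$-Lipschitz for $d$.
\item If $y$ is obtained from $x$ by lifting a path of length $t$ in $[0,1]^2$, then $d(x,y)\le Ct$.
\item For $x\in\K_0$, one has $d(x,\tau_kx)=2b_k(p)$.
\end{enumerate}
\end{proposition}

The proof is also in Appendix~\ref{app:prelim}.

\subsection{Main results}\label{subsec:results}

Our first statement controls the nodes of the Mappers of the filters $q_k$.

\begin{theorem}\label{th:nodes}
There is $\varepsilon\in(0,1/12)$ such that, for all $k\in\N$ and $S\in\Scal_k$, every $\varepsilon\rho_k$-component of $q_k^{-1}(S)$ in $(\K_0,d)$ has diameter at most $C\rho_k$.
\end{theorem}

The proof is in Appendix~\ref{app:nodes}. The difficulty is that a chain of small steps might slowly change the coordinates of coarser levels. We rule this out because all the cells of $\C_k(R)$ share the angle $z_R$. A chain cannot make $N_{R,k}z_R$ wind without either moving $q_k$ around a cell or crossing a slit.

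Our second statement says that maps into $L_1$ cannot keep the sheets apart. Let $\chi(p)=\dist(p,\R^2\setminus[0,1]^2)$.

\begin{theorem}\label{th:collapse}
Let $(\Omega,m)$ be a measure space and $F:\X\to L_1(\Omega,m)$ be a Lipschitz map. Then
$$\lim_{k\to\infty}\ \frac1{\rho_k}\int_{\K_0}\chi(p)\,\|F(x)-F(\tau_kx)\|_1\,d\mu(x)=0.$$
\end{theorem}

The proof is in Appendix~\ref{app:collapse}. It follows the strategy of Cheeger and Kleiner~\cite{CK10} for the Heisenberg group, which builds on~\cite{FSS}: the map is decomposed into functions of bounded variation, and the derivative of each of them has a nearly constant direction at small scales. In our setting, such a function is nearly invariant along the orthogonal lines, and these lines lead to the region where the two sheets coincide.

\begin{theorem}\label{th:main}
The compact metric space $\X$ has Nagata dimension one, and it admits no bi-Lipschitz embedding into any space $L_1(\Omega,m)$.
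\end{theorem}

\begin{proof}
The dimension is at most one by Lemma~\ref{lem:criterion}, Proposition~\ref{prop:basic} and Theorem~\ref{th:nodes}. It is not zero, since lifted segments are non-constant Lipschitz curves.

Assume that a Lipschitz map $F:\X\to L_1(\Omega,m)$ satisfies $\|F(x)-F(y)\|_1\ge d(x,y)$ for all $x,y$. Then $\|F(x)-F(\tau_kx)\|_1\ge2b_k(p)$. One has $b_k=\rho_k$ on a fraction $9/25$ of each cell of level $k$, and $\chi\ge1/5$ on $[1/5,4/5]^2$, which is a union of such cells when $k\ge1$. The quantity in Theorem~\ref{th:collapse} is therefore bounded below by a positive constant, a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}

We now derive consequences for the Lipschitz dimension (Section~\ref{subsec:david}) and for finite graphs (Section~\ref{subsec:graphs}).

\subsection{Lipschitz dimension}\label{subsec:david}

\begin{corollary}\label{cor:david}
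There is a compact metric space of Nagata dimension one and Lipschitz dimension larger than one.
\end{corollary}

\begin{proof}
By Theorems~\ref{th:CK} and~\ref{th:main}, the space $\X$ does not have Lipschitz dimension at most one.
\end{proof}

Thus, having a good cover at each scale is strictly weaker than having one real-valued filter that produces such covers at all scales.

\subsection{Finite metric graphs}\label{subsec:graphs}

A \emph{metric graph} is a connected graph whose edges are intervals of positive length, with the shortest path distance.

\begin{corollary}\label{cor:graphs}
There is a constant $c$ such that, for every $D$, some finite metric graph has Nagata dimension one with constant $c$, while its vertex set does not embed into $L_1$ with distortion $D$.
\end{corollary}

\begin{proof}
An ultraproduct of $L_1$ spaces is an $L_1$ space~\cite{Heinrich}. Hence, if all finite subsets of $\X$ embedded with distortion $D$, so would $\X$. Let $Y\subseteq\X$ be a finite subset that does not, and join each pair $x,y\in Y$ by an edge of length $d(x,y)$. The resulting metric graph contains $Y$ isometrically.

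Let $c_0$ be a constant for the Nagata dimension of $\X$, and let $r>0$. Color $Y$ as $\X$ is colored at scale $9r$. On an edge of length at most $8r$, give each point the color of a nearest endpoint. A longer edge can be cut into equal intervals with length in $(r,4r]$, and their number can be chosen of either parity. We can thus color them alternately, the first and last ones receiving the colors of the corresponding endpoints. Each of the other intervals is then an $r$-component of its color class. Every remaining point is within $4r$ of a vertex of its own color, so a monochromatic $r$-chain of such points yields a monochromatic $9r$-chain in $Y$. We can take $c=9c_0+8$.
\end{proof}

In particular, no embedding theorem for graphs of bounded treewidth can follow from their dimension bound~\cite{Liu} alone.

\section{Conclusion and future directions}\label{sec:conc}

We have shown that Nagata dimension one implies neither embeddability into $L_1$ nor Lipschitz dimension one. The construction rests on the fact that stochastic filters can push a square into a grid at every scale, while the square keeps its lines in all directions.

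Two questions are left open by our argument. First, we do not claim that $\X$ is doubling: many hidden angles are visible near a typical point, and it would be interesting to have a doubling example. Second, the proof of Theorem~\ref{th:collapse} is qualitative, so it does not say how fast the distortion in Corollary~\ref{cor:graphs} grows with the number of vertices.

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Proofs of Lemma~\ref{lem:angles} and Proposition~\ref{prop:basic}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:angles}]
A disc of radius $5^{-j}\rho_k$ meets at most $16$ cells of level $k+j$, so its $\nu_Q$-measure is at most $16\cdot9^{-j}$. Summing over annuli gives, uniformly in $p$,
$$\int_{|p-a|\le5^{-j}\rho_k}\frac{d\nu_Q(a)}{|p-a|}\le\frac C{\rho_k}\Big(\frac59\Big)^j.$$
Hence $|A_Q|\le C/\rho_k$, and $A_Q$ is a uniform limit of continuous fields, obtained by truncating the kernel.

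If $p$ is outside the core, it does not lie on a segment $[a,c_Q]$ with $a$ in the core. The principal argument in the definition of $\varphi_Q$ is therefore smooth, and differentiating under the integral gives $\nabla\varphi_Q=A_Q$.

When $p$ runs counterclockwise along $\partial Q$ at unit speed, the derivative of $\arg(p-a)$ is the distance from $a$ to the line containing the current side, divided by $|p-a|^2$. This is at least $1/(8\rho_k)$, and the total increase is $2\pi$. The same holds for the average $\varphi_Q$, whose derivative is also at most $C/\rho_k$. The last claim follows, because the arc length distance on $\partial Q$ is at most twice the Euclidean distance.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
1. There are finitely many coordinates of level $k$, and they are Borel and bounded by $2\pi\rho_k$. Thus $d$ is totally bounded, and each function $d(\cdot,y)$ is Borel.

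2. Let $Q,Q'$ be cells of level $k$ containing $p(x),p(y)$. If we can take $Q=Q'$, then $|q_k(x)-q_k(y)|\le2d(x,y)$. Otherwise $\Delta_Q(y)=\Delta_{Q'}(x)=0$, so both $|\Delta_Q(x)|$ and $|\Delta_{Q'}(y)|$ are at most $d(x,y)$. This gives $|q_k(x)-q_k(y)|\le3d(x,y)$.

3. Consider a lifted path with unit speed. The coordinate $h_k$ is $10$-Lipschitz along it. The coordinate $g_{R,k}$ is $2\pi$-Lipschitz, since $\beta_{R,k}$ is $1$-Lipschitz and $\sigma_{R,k}$ is locally constant where $\beta_{R,k}>0$. While $p$ stays in $Q\in\C_k(R)$, the first two terms on the right-hand side of~\eqref{eq:filter} have total derivative $A_Q\cdot\dot p$, by~\eqref{eq:selfsim}. The last term is $C/\rho_k$-Lipschitz, since $\sigma_{R,k}$ is locally constant outside the core and $1-\lambda_Q$ vanishes on a neighborhood of the core. By Lemma~\ref{lem:angles}, $\Delta_Q$ is then $C$-Lipschitz while $p\in Q$. As it vanishes on $\partial Q$, it is $C$-Lipschitz along the whole path.

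4. The only coordinate that depends on $s_k$ is $h_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:nodes}}\label{app:nodes}

In the three lemmas below, $R$ is a fixed root of level $\ell$. For $i\ge\ell$, we write $\C_i,N_i,U_i,\sigma_i,\beta_i$ for $\C_i(R),N_{R,i},U_{R,i},\sigma_{R,i},\beta_{R,i}$. The constants $C$ do not depend on $R$, on the levels, or on $\varepsilon$.

\subsubsection{Preliminary results}

The first two lemmas compare points that lie above the same point of the square.

\begin{lemma}\label{lem:upper}
Let $x,y\in\K_0$ lie above the same point $p$, with $z_R(y)=z_R(x)+\delta$ for some $\delta\in\R$, and let $i\ge\ell$. Set $e=\sigma_i(y)-\sigma_i(x)-N_i\delta\in2\pi\Z$ if $\beta_i(p)>0$, and $e=0$ otherwise. Then every coordinate $f$ of level $i$ attached to $R$ satisfies
$$|f(y)-f(x)|\le C\big(\rho_iN_i|\delta|+\beta_i(p)|e|\big).$$
\end{lemma}

\begin{proof}
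This is immediate for $g_{R,i}$. Consider $\Delta_Q$ with $Q\in\C_i$. We can assume that $p$ is in the interior of $Q$. If $p$ is in the core, then $\varphi_Q(q_i)$ changes by $N_i\delta$. Otherwise $\beta_i(p)>0$, and by~\eqref{eq:filter2} it changes by
$$\lambda_Q(p)\,(N_i\delta+e)\equiv\lambda_Q(p)\,N_i\delta-(1-\lambda_Q(p))\,e\pmod{2\pi}.$$
The function $\min\{\lambda_Q,1-\lambda_Q\}$ is at most $1/2$, is $10/\rho_i$-Lipschitz, and vanishes outside $R\cap U_i$. It is thus at most $10\beta_i/\rho_i$. In both cases, the change has norm at most $N_i|\delta|+10\beta_i(p)|e|/\rho_i$ in $\T$, and we conclude with Lemma~\ref{lem:angles}.
\end{proof}

\begin{lemma}\label{lem:lower}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $k\ge\ell$ and $\varepsilon\le\varepsilon_0$. Let $x,y\in\K_0$ lie above the same point $p\in R$, with $\dist(p,\partial R)\ge\rho_k$ and $d(x,y)\le\varepsilon\rho_k$. Then $z_R(y)=z_R(x)+\delta$ for some $\delta\in\R$ with $N_k|\delta|\le C\varepsilon$. Moreover,
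$$\sigma_i(y)-\sigma_i(x)=N_i\delta\qquad\text{whenever }\ell\le i\le k\text{ and }\beta_i(p)\ge\rho_k/20.$$
\end{lemma}

\begin{proof}
Let $\delta\in(-\pi,\pi]$ represent $z_R(y)-z_R(x)$. We claim that $\|N_i\delta\|_\T\le C_1\varepsilon$ for $\ell\le i\le k$, with an absolute constant $C_1$. If $|p|_Q\le3/10$ for some $Q\in\C_i$, then $\varphi_Q(q_i)$ changes by $N_i\delta$ between $x$ and $y$, while $q_i$ moves by at most $\varepsilon\rho_k$. The claim then follows from Lemma~\ref{lem:angles}. Otherwise $\beta_i(p)\ge\rho_k/20$, and the coordinate $g_{R,i}$ gives $|\sigma_i(y)-\sigma_i(x)|\le20\varepsilon$. The claim follows from~\eqref{eq:sigma}.

Since $N_\ell=1$, we have $N_\ell|\delta|\le C_1\varepsilon$. If $N_i|\delta|\le C_1\varepsilon$ with $i<k$, then $N_{i+1}|\delta|\le9C_1\varepsilon<\pi$ for $\varepsilon_0$ small. Hence $N_{i+1}|\delta|=\|N_{i+1}\delta\|_\T\le C_1\varepsilon$, and by induction $N_k|\delta|\le C_1\varepsilon$. Finally, if $\beta_i(p)\ge\rho_k/20$, the numbers $\sigma_i(y)-\sigma_i(x)$ and $N_i\delta$ are congruent modulo $2\pi$ and lie in $(-\pi,\pi)$, so they are equal.
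\end{proof}

From now on, we fix $k$, a piece $S\in\Scal_k$, and an $\varepsilon\rho_k$-chain $x_0,\dots,x_n$ in $q_k^{-1}(S)$. Let $B$ be a closed disc of radius $2\rho_k$ centered at a point of $S$. It contains $S$ and all the points $p(x_j)$.

\begin{lemma}\label{lem:drift}
If $\varepsilon$ is smaller than some absolute constant and $\ell\le i<k$, then every coordinate $f$ of level $i$ attached to $R$ satisfies $|f(x_n)-f(x_0)|\le C\rho_k$.
\end{lemma}

\begin{proof}
Assume first that $B$ is not contained in $\{p\in R:\dist(p,\partial R)\ge\rho_k\}$. Then every point of $B\cap R$ is within $5\rho_k$ of $\partial R$. As $f$ vanishes above $\partial R$ and outside $R$, item 3 of Proposition~\ref{prop:basic} gives $|f|\le C\rho_k$ above $B$, and we are done. We now assume that $B$ is contained in this set.\\

\textbf{Decomposition of the steps.} Let $S^+$ be the set of points of $\Gamma_k$ within distance $\rho_k/10$ of $S$. It is a cross or a segment, and its intersection with each cell of level $k$ is connected or empty. Let $x_j'$ be obtained from $x_j$ by lifting the segment $[p(x_j),p(x_{j+1})]\subseteq B$. By Proposition~\ref{prop:basic}, for $\varepsilon$ small, the filter $q_k$ stays in $S^+$ along this lift, and $d(x_j',x_{j+1})\le C\varepsilon\rho_k$. Lemma~\ref{lem:lower} then gives
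\begin{equation}\label{eq:steps}
z_R(x_{j+1})=z_R(x_j')+\delta_j,\qquad N_k|\delta_j|\le C\varepsilon.
\end{equation}

\textbf{A conserved label.} For each $P\in\C_k$, choose a continuous real branch $\tilde\varphi_P$ of $\varphi_P$ on the tree $S^+$. It is $C/\rho_k$-Lipschitz. For each cell $Q\ne P$ of level $k$ that meets $S^+$, let $\tilde\varphi_{P,Q}$ be the continuous real branch of $\varphi_P$ on $Q$ that agrees with $\tilde\varphi_P$ on $Q\cap S^+$. Let $\Lambda=\sum_{P\in\C_k}\lambda_P$.

Let $x$ be a point above $B$ with $q=q_k(x)\in S^+$, and let $Q$ be a cell of level $k$ containing $p$. For $P\in\C_k$, we set $\theta_P(x)=\tilde\varphi_P(q)$ if $P=Q$, and $\theta_P(x)=\tilde\varphi_{P,Q}(p)$ otherwise. If $p\in\partial Q$, then $q=p$ and both formulas give $\tilde\varphi_P(p)$, so the choice of $Q$ does not matter. We define
$$E(x)=\sum_{P\in\C_k}\theta_P(x)+(1-\Lambda(p))\,\sigma_k(x)\in\R,\qquad \kappa(x)=z_R-\frac{E(x)}{N_k}\in\T.$$
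One has $E(x)\equiv N_kz_R$ modulo $2\pi$. This follows from~\eqref{eq:filter} if $Q\in\C_k$, and from~\eqref{eq:sigma} otherwise. Thus $\kappa$ takes its values in a finite subgroup of $\T$, whose distinct elements are at least $2\pi/N_k$ apart.

Along the lift from $x_j$ to $x_j'$, the function $\kappa$ is continuous, and hence constant. Now compare $x_j'$ and $x_{j+1}$, which lie above the same point $p$. The terms $\theta_P$ with $P\ne Q$ are equal. The term $\theta_Q$, if present, changes by at most $C\varepsilon$. If $\Lambda(p)<1$, then $|p|_P>3/10$ for all $P\in\C_k$, so $\beta_k(p)\ge\rho_k/20$ and $\sigma_k$ changes by $N_k\delta_j$. With~\eqref{eq:steps}, we see that $\kappa$ changes by at most $C\varepsilon/N_k$. For $\varepsilon$ small, it does not change at all. Therefore
\begin{equation}\label{eq:label}
\kappa(x_0)=\kappa(x_n).
\end{equation}

\textbf{Total drift.} With $x,q,Q$ as above, let
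$$M(x)=(1-\Lambda(p))\,\sigma_k(x)+\mathbf 1_{Q\in\C_k}\int_{[p,q]}A_Q.$$
By Lemma~\ref{lem:angles}, $|M(x)|\le C$. The segment $[p,q]$ lies in $Q$. By~\eqref{eq:selfsim}, lifting it from $x$ leads to a point above $q$ whose angle $z_R$ equals
\begin{equation}\label{eq:transport}
\kappa(x)+\frac1{N_k}\Big(\sum_{P\in\C_k}\tilde\varphi_P(q)+M(x)\Big).
\end{equation}
If we go on by lifting a path in $S^+$ from $q$ to $q'$, the angle is given by the same formula with $\tilde\varphi_P(q')$ in place of $\tilde\varphi_P(q)$.

Let $y$ be obtained from $x_0$ by lifting the following path: the segment from $p(x_0)$ to $q_k(x_0)$, the path in $S$ from $q_k(x_0)$ to $q_k(x_n)$, and the segment from $q_k(x_n)$ to $p(x_n)$. This path lies in $B$ and has length at most $4\rho_k$, so $|f(y)-f(x_0)|\le C\rho_k$. The points $y$ and $x_n$ lie above the same point. Lifting a given path preserves differences of angles, so~\eqref{eq:label} and~\eqref{eq:transport} give
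$$z_R(x_n)=z_R(y)+\delta,\qquad\text{with }\ \delta=\frac{M(x_n)-M(x_0)}{N_k}\ \text{ and }\ N_k|\delta|\le C.$$

\textbf{Conclusion.} We apply Lemma~\ref{lem:upper} to $y$ and $x_n$ with this value of $\delta$. Its first term satisfies
$$\rho_iN_i|\delta|\le C\rho_i\,9^{i-k}=C\rho_k(5/9)^{k-i}\le C\rho_k.$$
Moreover $|e|\le2\pi+N_i|\delta|\le C$. If $\beta_i(p(x_n))\le6\rho_k$, the second term is thus at most $C\rho_k$ as well.

It remains to treat the case $\beta_i(p(x_n))>6\rho_k$, for which we show that $e=0$. In this case $\beta_i>2\rho_k$ on $B$. Each cell of $\C_k$ has diameter less than $2\rho_k$ and meets the support of $\nu_R$, which lies outside $U_i$. So $B$ meets no cell of $\C_k$. Consequently $\beta_k\ge\rho_k/20$ on $B$, and $M=\sigma_k$ on the chain. Both $\sigma_i$ and $\sigma_k$ are constant along lifts of paths in $B$. Applying Lemma~\ref{lem:lower} at each step, we get
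$$\sigma_i(x_n)-\sigma_i(x_0)=N_i\sum_j\delta_j,\qquad\sigma_k(x_n)-\sigma_k(x_0)=N_k\sum_j\delta_j.$$
The second equality gives $\delta=\sum_j\delta_j$. Since $\sigma_i(y)=\sigma_i(x_0)$, the first one gives $e=0$.

In both cases $|f(x_n)-f(y)|\le C\rho_k$, which proves the lemma.
\end{proof}

\subsubsection{Main part of the proof of Theorem~\ref{th:nodes}}

Fix $\varepsilon<1/12$ small enough for Lemma~\ref{lem:drift}. We have to show that $d(x_0,x_n)\le C\rho_k$. First, $|p(x_0)-p(x_n)|\le4\rho_k$, and all coordinates of level at least $k$ are bounded by $2\pi\rho_k$. The displacements and slits of level less than $k$ are handled by Lemma~\ref{lem:drift}.

Finally, consider $h_i$ with $i<k$. If $b_i>\rho_k$ everywhere on $B$, a step that changes $s_i$ would change $h_i$ by more than $2\rho_k$. Thus $s_i$ is constant along the chain, and $|h_i(x_n)-h_i(x_0)|\le40\rho_k$. Otherwise $b_i\le41\rho_k$ on $B$, and $|h_i|\le41\rho_k$ along the chain. This completes the proof.\qed

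\subsection{Proof of Theorem~\ref{th:collapse}}\label{app:collapse}

\subsubsection{Functions of bounded variation}

Let $e_1,e_2$ be the canonical basis of $\R^2$. For $u\in L_1(\K,\mu)$, we set
$$\Var(u)=\sum_{j=1}^2\liminf_{n\to\infty}\,2^n\big\|u\circ\Phi_{e_j}^{2^{-n}}-u\big\|_{L_1(\mu)}.$$

\begin{lemma}\label{lem:bv}
If $\Var(u)<\infty$, there is an $\R^2$-valued Borel measure $Du$ on $\K$, with $|Du|(\K)\le\Var(u)$, such that
\begin{equation}\label{eq:bv}
\int\eta\,|u\circ\Phi_v^t-u|\,d\mu\le\int_0^t\int\eta\circ\Phi_v^{-\tau}\,d|v\cdot Du|\,d\tau
\end{equation}
for all $v\in\R^2$, all $t>0$ and all bounded continuous functions $\eta\ge0$.
\end{lemma}

\begin{proof}
Let $\D$ be the set of compactly supported functions on $\K$ that depend on finitely many of the variables $p,z_R,s_k$ and are $C^1$ in $(p,z)$. It is dense in $C_0(\K)$ by the Stone--Weierstrass theorem. The derivative of $\psi\in\D$ along the flow $\Phi_v$ is
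$$V_v\psi=\partial_v\psi+\sum_R(A_R(p)\cdot v)\,\partial_{z_R}\psi,$$
where $\partial_v$ is the derivative in the variable $p$ in the direction $v$. This expression is linear in $v$. Since the flows preserve $\mu$,
$$\Big|\int u\,V_{e_j}\psi\,d\mu\Big|=\lim_{t\to0}\frac1{|t|}\Big|\int(u\circ\Phi_{e_j}^t-u)\,\psi\,d\mu\Big|\le\|\psi\|_\infty\liminf_{n\to\infty}2^n\big\|u\circ\Phi_{e_j}^{2^{-n}}-u\big\|_{L_1(\mu)}.$$
By the Riesz representation theorem, there is a measure $Du$ with $|Du|(\K)\le\Var(u)$ such that
\begin{equation}\label{eq:parts}
-\int u\,V_v\psi\,d\mu=\int\psi\,d(v\cdot Du)\qquad\text{for all }\psi\in\D\text{ and }v\in\R^2.
\end{equation}

Fix $v$ and $\psi\in\D$, and let $\psi_\tau=\psi\circ\Phi_v^{-\tau}$. This function need not be in $\D$, because the fields $A_R$ are only known to be continuous. However, it has compact support and depends on finitely many variables, and its derivatives $\partial_{z_R}\psi_\tau$ and $\partial_v\psi_\tau$ exist and are continuous. Indeed,
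$$\partial_v\int_0^\tau A_R(p-\tau'v)\cdot v\,d\tau'=\big(A_R(p)-A_R(p-\tau v)\big)\cdot v.$$
The chain rule also gives $V_v\psi_\tau=(V_v\psi)\circ\Phi_v^{-\tau}=-\partial_\tau\psi_\tau$. Mollifying $\psi_\tau$ in the variable $p$ produces functions of $\D$, supported in a fixed compact set, that converge uniformly to $\psi_\tau$ together with their derivatives $\partial_v$ and $\partial_{z_R}$. Hence~\eqref{eq:parts} holds for $\psi_\tau$. It follows that
$$\int\psi\,(u\circ\Phi_v^t-u)\,d\mu=\int u\,(\psi_t-\psi_0)\,d\mu=\int_0^t\int\psi\circ\Phi_v^{-\tau}\,d(v\cdot Du)\,d\tau.$$
By density, the signed measure $(u\circ\Phi_v^t-u)\,\mu$ is the integral over $\tau\in[0,t]$ of the push forwards of $v\cdot Du$ by $\Phi_v^{-\tau}$. Taking total variations gives~\eqref{eq:bv}.
\end{proof}

\begin{lemma}\label{lem:scalar}
Assume that $\Var(u)<\infty$ and that, for every $k$, one has $u=u\circ\tau_k$ almost everywhere on $\{b_k(p)=0\}$. Then $\rho_k^{-1}\|u-u\circ\tau_k\|_{L_1(\mu)}$ is at most $40\,\Var(u)$ for all $k$, and it tends to $0$ as $k\to\infty$.
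\end{lemma}

\begin{proof}
Let $w_k=u-u\circ\tau_k$, and let $v$ be a unit vector. The function $b_k$ vanishes within distance $\rho_k/10$ of the lines of the grid of mesh $\rho_k$ in $\R^2$, and every ray meets one of these lines within distance $\sqrt2\rho_k$. For every $p$, the set of $t\in[0,2\rho_k]$ with $b_k(p+tv)=0$ thus has measure at least $\rho_k/10$. Therefore, for almost every $x$,
$$|w_k(x)|\le\frac{10}{\rho_k}\int_0^{2\rho_k}|w_k(\Phi_v^tx)-w_k(x)|\,dt.$$
Let $\eta\ge0$ be bounded and continuous, with $\eta\circ\tau_k=\eta$. As $\tau_k$ preserves $\mu$ and commutes with the flows, the integral of $\eta\,|w_k\circ\Phi_v^t-w_k|$ is at most twice that of $\eta\,|u\circ\Phi_v^t-u|$. With~\eqref{eq:bv}, we obtain
\begin{equation}\label{eq:poincare}
\frac1{\rho_k}\int\eta\,|w_k|\,d\mu\le40\sup_{0\le\tau\le2\rho_k}\int\eta\circ\Phi_v^{-\tau}\,d|v\cdot Du|.
\end{equation}
The choice $\eta=1$ proves the first claim.

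For the second claim, write $Du=\mathbf n\,|Du|$ with $|\mathbf n|=1$, and let $\gamma>0$. By density, there is a map $\mathbf n_0:\K\to\R^2$, with components in $\D$, such that $\int|\mathbf n-\mathbf n_0|\,d|Du|\le\gamma$. Take a finite continuous partition of unity $(\xi_j)$ on a closed disc containing the range of $\mathbf n_0$, whose supports have diameter at most $\gamma$. Let $v_j$ be a unit vector orthogonal to some vector in the support of $\xi_j$, and let $\eta_j=\xi_j\circ\mathbf n_0$. Then $\sum_j\eta_j=1$, and $|v_j\cdot\mathbf n_0|\le\gamma$ wherever $\eta_j\ne0$.

The functions $\eta_j$ depend on finitely many signs, so they are invariant under $\tau_k$ for $k$ large. We apply~\eqref{eq:poincare} to each pair $(\eta_j,v_j)$ and sum over $j$. By dominated convergence,
\begin{align*}
\limsup_{k\to\infty}\frac{\|w_k\|_{L_1(\mu)}}{\rho_k}&\le40\sum_j\int\eta_j\,|v_j\cdot\mathbf n|\,d|Du|\\
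&\le40\int\big(\gamma+|\mathbf n-\mathbf n_0|\big)\,d|Du|\le40\,\gamma\,(\Var(u)+1).
\end{align*}
Since $\gamma$ is arbitrary, the lemma follows.
\end{proof}

\subsubsection{Main part of the proof of Theorem~\ref{th:collapse}}

As $\X$ is compact, $F$ is bounded and has separable range, and we can assume that $m$ is $\sigma$-finite. Define $G:\K\to L_1(\Omega,m)$ by $G(x)=\chi(p)F(x)$ on $\K_0$, and $G=0$ elsewhere. By item 1 of Proposition~\ref{prop:basic}, $G$ is Bochner integrable. We can thus write $G(x)(\omega)=u_\omega(x)$ for a function $(x,\omega)\mapsto u_\omega(x)$ in $L_1(\mu\otimes m)$.

The function $\chi$ is Lipschitz and vanishes on the boundary of the square. By item 3 of Proposition~\ref{prop:basic}, there is a constant $C_F$, depending on $F$, such that $\|G(\Phi_{e_j}^tx)-G(x)\|_1\le C_F\,t$ for all $x\in\K$, $t>0$ and $j\in\{1,2\}$. For $t\le1$, the left-hand side vanishes outside a set of $\mu$-measure at most $2$. Fubini's theorem and Fatou's lemma then give
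$$\int_\Omega\Var(u_\omega)\,dm(\omega)\le4C_F<\infty.$$
By item 4 of Proposition~\ref{prop:basic}, $G(x)=G(\tau_kx)$ whenever $b_k(p)=0$. Hence $u_\omega$ satisfies the assumptions of Lemma~\ref{lem:scalar} for $m$-almost every $\omega$. Finally,
$$\frac1{\rho_k}\int_{\K_0}\chi(p)\,\|F(x)-F(\tau_kx)\|_1\,d\mu(x)=\int_\Omega\frac{\|u_\omega-u_\omega\circ\tau_k\|_{L_1(\mu)}}{\rho_k}\,dm(\omega).$$
By Lemma~\ref{lem:scalar}, the last integrand tends to $0$ and is dominated by $40\,\Var(u_\omega)$. The theorem follows by dominated convergence.\qed

\end{document}
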